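\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newtheorem{example}{Example}
\newtheorem{open}{Open problem}

\title{Draws in percolation games on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each site of $\Z^d$ is independently a trap with probability $p$, a target with probability $q$, and otherwise open. Two players take turns to move a token in a positive coordinate direction. A move to a trap loses, and a move to a target wins. We prove the conjecture of Holroyd, Marcovici and Martin that this game has draws in every dimension $d\ge 3$ when $p+q$ is small. We also find the whole phase diagram as $d\to\infty$: there is an asymptotically sharp transition at $d(1-p-q)(1-q)^{d-1}=e$.
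\end{abstract}

\section{Introduction}
Let $d\ge 2$, let $e_1,\dots,e_d$ be the standard basis of $\Z^d$, and let $o$ be the origin. Declare each site, independently, to be a \emph{trap} with probability $p$, a \emph{target} with probability $q$, and \emph{open} otherwise. In the \emph{percolation game} of Holroyd, Marcovici and Martin \cite{HMM}, two players who see the whole environment alternately move a token from its current site $x$ to one of the sites $x+e_i$. Whoever moves it to a trap loses, and whoever moves it to a target wins. When $d=2$ and $p+q>0$, one of the players almost surely has a winning strategy \cite{HMM}. Our aim is to establish two facts about higher dimensions.
\begin{itemize}
\item For every $d\ge 3$ and small $p+q$, with positive probability neither player can force a win. This was conjectured in \cite{HMM}.
\item Although the probability of a draw has no evident monotonicity in $p$ or $q$, its phase transition becomes sharp as $d\to\infty$, and takes place along an explicit curve.
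\end{itemize}
The first of these holds for a wide class of move sets, which we now introduce.

\subsection{Games and main results}
Write $|x|$ for the $\ell^1$ norm of $x\in\R^d$, and call $h(x)=\sum_i x_i$ the \emph{level} of $x$. Let $A\subset\Z^d$ be finite and non-empty. In the game with \emph{move set} $A$, the token may be moved from $x$ to any site of $x+A$. The state of the starting site is ignored. A site is a \emph{win} if the first player can force a win starting there, a \emph{loss} if the second player can, and a \emph{draw} otherwise. By K\"onig's lemma, a player who can force a win can do so in a bounded number of moves. Let $D(p,q)$ be the probability that $o$ is a draw. Requiring the starting site to be open would multiply this by $1-p-q$.

For a linear functional $L$ on $\R^d$, set
\[\psi(L)=\max_{a\in A}L(a)+\min_{a\in A}L(a).\]
Either player can ensure that $L$ increases by at least $\psi(L)$ in each round of two moves.

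\begin{condition}\label{cond}
For every $v\in\R^d\setminus\{o\}$ there is a linear functional $L$ with $L(v)=0$ and $\psi(L)\ne 0$.
\end{condition}
Equivalently, no projection of the convex hull of $A$ along a line is symmetric about the origin.

\begin{example}\label{exa:standard}
The \emph{standard game} has $A=\{e_1,\dots,e_d\}$. It satisfies Condition \ref{cond} when $d\ge 3$. Indeed, if $h(v)=0$ we may take $L=h$. Otherwise scale $v$ so that $h(v)=1$. Since $d\ge3$, some $v_i$ differs from $1/2$. Then $L(x)=x_i-v_ih(x)$ has $L(v)=0$ and $\psi(L)=1-2v_i\neq0$.
\end{example}

\begin{theorem}\label{thm:draws}
Under Condition \ref{cond} there is a constant $C=C(A)$ such that
\[D(p,q)\ge 1-C(p+q).\]
In particular, for every $d\ge 3$ the standard game is drawn with positive probability when $p+q$ is small enough.
\end{theorem}

In \cite{HMM}, draws are obtained on certain other directed graphs, such as an orientation of the even sublattice of $\Z^d$, through a reduction to the hard-core model in dimension $d-1$. That reduction needs a symmetry which the standard orientation lacks. See \cite{BKPR} for other move sets in the plane, and \cite{BHMW} for an undirected game.

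Our second theorem concerns the standard game. Let
\[\Lambda=\Lambda(d,p,q)=d(1-p-q)(1-q)^{d-1}.\]
For $\lambda\in[0,\infty)$ let $g(t)=e^{-\lambda t}$, and let $t_-(\lambda)$ and $t_+(\lambda)$ be the smallest and largest fixed points of $g\circ g$ in $[0,1]$. Set $t_-(\infty)=0$ and $t_+(\infty)=1$. Then $t_-<t_+$ exactly when $\lambda>e$ (see Lemma \ref{lem:g}).

\begin{theorem}\label{thm:sharp}
Consider the standard game. Let $d\to\infty$, possibly along a subsequence, with $p$ and $q<1$ depending on $d$ in such a way that $\Lambda\to\lambda\in[0,\infty]$. Then
\begin{itemize}
\item[(i)] $(1-q)^{-d}D(p,q)\to t_+(\lambda)-t_-(\lambda)$, and
\item[(ii)] if $\lambda<e$ then $D(p,q)=0$ for all large $d$.
\end{itemize}
\end{theorem}
The factor $(1-q)^d$ is the probability that the first player has no target within one move. Since $[0,\infty]$ is compact, we obtain a statement that is uniform in the parameters.

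\begin{corollary}\label{cor:diagram}
For each $\epsilon>0$ there is a $d_0$ such that, for the standard game with $d\ge d_0$ and any $p,q$,
\begin{itemize}
\item[] if $\Lambda\le e-\epsilon$ then $D(p,q)=0$, and
\item[] if $\Lambda\ge e+\epsilon$ then $D(p,q)>0$.
\end{itemize}
\end{corollary}

\begin{example}
In the \emph{trapping game} ($q=0$) the transition is at $1-p=(e+o(1))/d$. In the \emph{target game} ($p=0$) it is at $q=(\log d-1+o(1))/d$.
\end{example}

The limit in Theorem \ref{thm:sharp}(i) is the probability of a draw on a Galton--Watson tree with Poisson($\lambda$) offspring. The threshold $e$ for that tree goes back to Karp and Sipser \cite{KS}; see also \cite{HM}. Local convergence to the tree gives only the upper bound in (i), since a draw cannot be certified in a finite region. The analogous comparison of lattice and tree thresholds for the hard-core model is a well-known problem \cite{GK}. Our argument uses the orientation and does not address it.

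The proofs rest on an idea of Holmes and Salisbury \cite{HS}. They control a non-monotone random directed graph by showing that the boundary of a forward cluster is a \emph{barrier}, and that this barrier also confines a larger, monotone model. A related duality underlies Lipschitz percolation \cite{DDGHS}. We build barriers from forward clusters of an auxiliary graph whose vertices are defects, and assemble them into finite cages (Proposition \ref{prop:cages}). For Theorem \ref{thm:draws} the cages confine the losses. Near the transition losses are not rare, so for Theorem \ref{thm:sharp} we instead confine the sites at which the local \emph{density} of losses is atypical.

For fixed $d$, Proposition \ref{prop:cages} is essentially known. It is a form of Toom's stability theorem \cite{Toom} and of its counterpart for subcritical bootstrap percolation \cite{BBPS,BBMS,HSz}. What is new in Theorem \ref{thm:draws} is that such a result applies to the game, taken two moves at a time. (Toom contours were used for a different game in \cite{CSS}.) We prove the proposition in full because Theorem \ref{thm:sharp} requires dependent defects and a constant that is subexponential in $d$. Nested cages come from \cite{BBPS,BBMS}, and the decomposition of defects by scale from \cite{Gacs,DRS}.

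Our results leave the following question unanswered.
\begin{open}
Fix $d\ge 3$. In the standard game, is $\{p:D(p,0)>0\}$ an interval?
\end{open}

Section \ref{sec:barriers} constructs the barriers and proves Theorem \ref{thm:draws}. Section \ref{sec:densities} proves Theorem \ref{thm:sharp}.

\section{Barriers: Proof of Theorem \ref{thm:draws}}\label{sec:barriers}
We first show that the zero set of a function can be bent slightly so as to keep clear of a sparse set of obstacles.

\begin{lemma}\label{lem:barrier}
Let $Z\subset\Z^d$, $w:Z\to(0,\infty)$, $\gamma>0$ and $H\ge 0$. Suppose that
\begin{equation}\label{chain}
2\sum_{i=1}^m w(z_i)-\gamma\sum_{i=1}^{m-1}|z_{i+1}-z_i|\le H
\end{equation}
whenever $z_1,\dots,z_m\in Z$ are distinct. Then for any $f:\Z^d\to\R$ there is a function $\phi:\Z^d\to\R$, called a \emph{barrier}, such that
\begin{itemize}
\item[(b1)] $f-H\le\phi\le f$,
\item[(b2)] $\phi-f$ is $\gamma$-Lipschitz,
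\item[(b3)] $|\phi(z)|\ge w(z)$ for every $z\in Z$.
\end{itemize}
\end{lemma}
\begin{proof}
For $z\in Z$ let
\[f_z(x)=f(x)-f(z)-w(z)+\gamma|x-z|.\]
Place an arrow from $z$ to $z'\in Z$ if $f_z(z')<w(z')$, that is, if
\begin{equation}\label{arrow}
f(z')-f(z)<w(z)+w(z')-\gamma|z'-z|.
\end{equation}
Let $\mc{C}$ be the forward cluster of $\{z\in Z:f(z)<w(z)\}$, meaning this set together with everything that can be reached from it along arrows. Define
\[\phi=\min\Big(f,\inf_{z\in\mc{C}}f_z\Big).\]

Each $z\in\mc{C}$ is the endpoint of a self-avoiding path of arrows $z_1,\dots,z_m$ with $f(z_1)<w(z_1)$. Summing \eqref{arrow} along this path and using \eqref{chain} gives $f(z)+w(z)\le H$. Hence $f_z\ge f-H$, which proves (b1). Property (b2) holds since $\phi-f$ is an infimum of $\gamma$-Lipschitz functions.

If $z\in\mc{C}$ then $\phi(z)\le f_z(z)=-w(z)$. If $z\in Z\setminus\mc{C}$ then $f(z)\ge w(z)$ and no arrow leads from $\mc{C}$ to $z$, so $\phi(z)\ge w(z)$. This proves (b3).
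\end{proof}

The sets that such barriers will confine are the following.

\begin{definition}\label{def:supported}
Let $s\ge 2$ be an integer and $W,X\subset\Z^d$. We say that $W$ is \emph{$s$-supported by $X$} if there are a function $\rho:W\to\{0,1,\dots\}$ and a finite family $\mc{L}$ of linear functionals such that
\begin{itemize}
\item[(s1)] $|v|/s\le\max_{L\in\mc{L}}L(v)\le|v|$ for every $v\in\R^d$,
\item[(s2)] for each $x\in W\setminus X$ and $L\in\mc{L}$ there is a $y\in W$ with
\[\rho(y)<\rho(x),\qquad |y-x|\le s,\qquad L(y-x)\ge 1/s.\]
\end{itemize}
A random set $X$ is \emph{$(s,\epsilon)$-sparse} if $\P(S\subset X)\le\epsilon^{\#S}$ for every finite $S\subset\Z^d$ whose points are at mutual distances greater than $s$.
\end{definition}

\begin{proposition}\label{prop:cages}
For each $s$ there are finite constants $K_d(s)$, with $\log K_d(s)=o(d)$ as $d\to\infty$, such that the following holds. If $X$ is $(s,\epsilon)$-sparse and the random set $W$ is almost surely $s$-supported by $X$, then
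\[\P(x\in W)\le K_d(s)\,\epsilon\quad\text{for every }x\in\Z^d.\]
\end{proposition}

To prove this we sort the points of $X$ by scale. Let
\[r_0=4s,\qquad R_k=28s^32^kr_k,\qquad r_{k+1}=6R_k,\]
and write $B(x,r)=\{y\in\Z^d:|y-x|\le r\}$. Put $X_0=X$ and
\[X_{k+1}=\{x\in X_k:\ r_k<|y-x|\le R_k\text{ for some }y\in X_k\}.\]

\begin{lemma}\label{lem:cages}
If $W$ is $s$-supported by $X$ and $\bigcap_kX_k=\varnothing$, then
\[W\subset\bigcup_{k\ge0}\bigcup_{z\in X_k}B(z,R_k).\]
\end{lemma}
\begin{proof}
Let $Z_k$ be a maximal subset of $X_k\setminus X_{k+1}$ with mutual distances greater than $r_k$. By the definition of $X_{k+1}$, these distances in fact exceed $R_k$. Every point of $X$ lies in $B(z,r_k)$ for some $k$ and some $z\in Z_k$.

Fix $k$. We apply Lemma \ref{lem:barrier} to $Z=\bigcup_{j<k}Z_j$, with $w=7sr_j$ on $Z_j$, and with $\gamma=s^{-2}$. A sequence of distinct points of total length $\ell$ contains at most $1+\ell/R_j$ points of $Z_j$. The left side of \eqref{chain} is therefore at most
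\[14s\sum_{j<k}r_j+\ell\Big(14s\sum_{j\ge0}\frac{r_j}{R_j}-s^{-2}\Big)=14s\sum_{j<k}r_j\le r_k,\]
so we may take $H=r_k$. For $z\in Z_k$ and $L\in\mc{L}$, let $\phi_{z,L}$ be the barrier for $f(x)=L(x-z)-2r_k$. It is $2$-Lipschitz, by (s1) and (b2). The \emph{cage} of $z$ is
\[T_z=\{x\in\Z^d:\phi_{z,L}(x)<0\text{ for all }L\in\mc{L}\}.\]
By (s1) and (b1),
\begin{equation}\label{cagesize}
B(z,r_k)\subset T_z\subset B(z,3sr_k).
\end{equation}
In particular the cages cover $X$, and it is enough to show that they cover $W$.

We claim that a site $x$ outside all cages is within distance $s$ of at most one cage. Suppose that it is within distance $s$ of $T_z$ and $T_{z'}$, where $z\in Z_k$ and $z'\in Z_j$ are distinct and $j\le k$. If $j=k$ then \eqref{cagesize} gives $|z-z'|\le 6sr_k+2s<R_k$, which is impossible. If $j<k$, choose $L$ with $\phi_{z,L}(x)\ge0$. This barrier is negative at some point of $B(x,s)$, so $\phi_{z,L}(x)<2s$. As $|x-z'|\le 3sr_j+s$, we get
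\[|\phi_{z,L}(z')|<2s+2(3sr_j+s)\le 7sr_j,\]
contrary to (b3). The claim follows.

Now suppose that some $x\in W$ is outside all cages, and choose such an $x$ with $\rho(x)$ minimal. Then $x\notin X$. If there is a cage $T_z$ within distance $s$ of $x$, choose $L$ with $\phi_{z,L}(x)\ge0$. If there is none, choose any $L\in\mc{L}$. Let $y$ be given by (s2). By the claim, the only cage that could contain $y$ is $T_z$, in the first case. But there (b2) gives
\[\phi_{z,L}(y)\ge\phi_{z,L}(x)+L(y-x)-s^{-2}|y-x|\ge0.\]
So $y\in W$ is outside all cages and $\rho(y)<\rho(x)$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:cages}}]
The only \emph{$0$-witness} for $x$ is $\{x\}$. A \emph{$(k+1)$-witness} for $x$ is the union of a $k$-witness for $x$ and a $k$-witness for some $y$ with $r_k<|y-x|\le R_k$. If $x\in X_k$ then $X$ contains a $k$-witness for $x$.

A $k$-witness for $x$ lies within distance $\sum_{j<k}R_j\le r_k/3$ of $x$. The two halves of a $(k+1)$-witness are therefore more than $r_k/3>s$ apart. By induction, a $k$-witness consists of $2^k$ points at mutual distances greater than $s$.

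Let $V_k=\#B(o,R_k)$, and define $M_d$ by
\[\log M_d=\sum_{j\ge0}2^{-j}\log V_j.\]
We have $d^{-1}\log V_j\le\log(2R_j+1)=O(1+j^2)$, uniformly in $d$. Also $d^{-1}\log V_j\le d^{-1}R_j\log(2d+1)\to0$ for each fixed $j$. So $M_d$ is finite, and $\log M_d=o(d)$ by dominated convergence.

The number $n_k$ of $k$-witnesses for a given site satisfies $n_0=1$ and $n_{k+1}\le V_kn_k^2$. Thus $2^{-k}\log n_k\le\sum_{j<k}2^{-j-1}\log V_j$, and
\[\P\big(X_k\cap B(x,R_k)\ne\varnothing\big)\le V_kn_k\epsilon^{2^k}\le(M_d\epsilon)^{2^k}.\]
Set $K_d(s)=2M_d$. We may assume $M_d\epsilon\le1/2$, as the bound is otherwise trivial. Then $\bigcap_kX_k=\varnothing$ almost surely, and Lemma \ref{lem:cages} gives
\[\P(x\in W)\le\sum_{k\ge0}(M_d\epsilon)^{2^k}\le2M_d\epsilon.\qedhere\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:draws}}]
Let $W$ be the set of losses. For $x\in W$, let $\rho(x)$ be the least number of moves within which the second player can force a win from $x$. Let $X$ be the set of $x$ for which some site of $(x+A)\cup(x+A+A)$ is not open.

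Suppose that $x\in W\setminus X$ and that the first player makes a move $a\in A$. The game cannot end with this move or the next. An optimal reply $a'$ therefore leads to a site $y=x+a+a'\in W$ with $\rho(y)<\rho(x)$. If $a$ maximises a functional $L$ over $A$, then $L(y-x)\ge\psi(L)$.

For each $v$ with $|v|=1$, take $L$ as in Condition \ref{cond}. Since $\psi(-L)=-\psi(L)$, we may assume $\psi(L)>0$. A small perturbation makes $L(v)>0$ while keeping $\psi(L)>0$, and we then scale $L$ to be $1$-Lipschitz. By compactness of the unit sphere, a finite family $\mc{L}$ of these functionals satisfies (s1) for large $s$. Increase $s$ so that $s\ge4\max_{a\in A}|a|$ and $\psi(L)\ge1/s$ for all $L\in\mc{L}$.

Then $W$ is $s$-supported by $X$. By independence, $X$ is $(s,\epsilon)$-sparse with $\epsilon=2(\#A)^2(p+q)$. Proposition \ref{prop:cages} shows that each site is a loss with probability at most $K_d(s)\epsilon$. If $o$ is a win then some site of $A$ is a target or a loss. Hence
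\[1-D(p,q)\le K_d(s)\epsilon+\#A\,\big(q+K_d(s)\epsilon\big),\]
which is the required bound. The last assertion follows from Example \ref{exa:standard}.
\end{proof}

\section{Local densities: Proof of Theorem \ref{thm:sharp}}\label{sec:densities}
From now on we consider the standard game, with $q<1$. The sites $x+e_i$ are the \emph{children} of $x$. We will use Proposition \ref{prop:cages} through the following criterion, in which $s$ does not depend on $d$.

\begin{lemma}\label{lem:criteria}
Let $W,X\subset\Z^d$, with $h\le n$ on $W$ for some integer $n$.
\begin{itemize}
\item[(a)] Let $2/d\le\alpha\le1$. If every $x\in W\setminus X$ has at least $\alpha d$ children in $W$, then $W$ is $s$-supported by $X$ for every $s\ge4/\alpha$.
\item[(b)] Let $d\ge8$. Suppose that for every $x\in W\setminus X$, more than $3d/4$ of the children of $x$ have a child in $W$. Then $W$ is $8$-supported by $X$.
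\end{itemize}
\end{lemma}
\begin{proof}
Take $\rho=n-h$. For each $v\in\R^d$, with positive and negative parts $v^+$ and $v^-$, we define a $1$-Lipschitz functional $L$. Only finitely many functionals arise, and they form $\mc{L}$.

(a) Let $m=\lceil\alpha d\rceil-1\ge\alpha d/2$, and let $J$ index the $m$ smallest coordinates of $v$. Set $L(e_i)=1$ if $v_i\ge0$. If $v_i<0$, set $L(e_i)=-1$ for $i\in J$ and $L(e_i)=\alpha/4$ for $i\notin J$. Then
\[L(v)\ge|v^+|+\Big(\frac md-\frac\alpha4\Big)|v^-|\ge\frac\alpha4|v|.\]
Since $m<\alpha d$, each $x\in W\setminus X$ has a child $x+e_i\in W$ with $i\notin J$, and $L(e_i)\ge\alpha/4$.

(b) Let $J$ index the $\lfloor d/3\rfloor$ largest coordinates of $v$. Set $L(e_i)=1$ if $i\in J$ or $v_i\ge0$, and $L(e_i)=-3/4$ otherwise. The coordinates in $J$ carry at most a third of $|v^-|$, so
\[L(v)\ge|v^+|+\Big(\frac34\cdot\frac23-\frac13\Big)|v^-|\ge\frac16|v|.\]
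Since $\#J\ge d/4$, for each $x\in W\setminus X$ there are $i\in J$ and $j$ with $x+e_i+e_j\in W$, and $L(e_i+e_j)\ge1/4$.
\end{proof}

We next eliminate the targets. Let $(\tau_x)$ and $(\xi_x)$ be independent Bernoulli variables, with parameters $q$ and $(1-p-q)/(1-q)$ respectively. The site $x$ is a target if $\tau_x=1$. Otherwise it is open if $\xi_x=1$, and a trap if $\xi_x=0$. Call $x$ \emph{quiet} if none of its children is a target, and \emph{usable} if it is quiet and $\xi_x=1$. Let $\omega_x$ be the indicator that $x$ is usable, so that $\E\omega_x=\Lambda/d$.

In the \emph{reduced game} a player may move only to a usable child, and loses if there is none. From a quiet site the two games have the same outcome. Indeed, a usable child of a quiet site is open and quiet, while any other child is a trap or allows the opponent to win at once. A site that is not quiet is a win in the original game.

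The variables $\omega$ on different levels are independent, and those on levels $m$ and above are measurable with respect to
\[\mc{F}_m=\sigma\big(\xi_x:h(x)\ge m;\ \ \tau_x:h(x)\ge m+1\big).\]
The outcome of the reduced game from $x$ is $\mc{F}_{h(x)+1}$-measurable, so it is independent of whether $x$ is quiet. Thus
\[\delta:=(1-q)^{-d}D(p,q)\]
is the probability that $o$ is a draw in the reduced game. Wins, losses and draws now refer to that game.

For an integer $n$, let $N_n=1$ on level $n$, and for $h(x)<n$ define
\[N_n(x)=\prod_{i=1}^d\big(1-\omega_{x+e_i}N_n(x+e_i)\big),\qquad F_n(x)=\frac1d\sum_{i=1}^dN_n(x+e_i).\]
So $N_n(x)$ is the indicator that $x$ is a loss when the player who moves to level $n$ is declared the winner. It is $\mc{F}_{h(x)+1}$-measurable. As $n-h(x)\to\infty$ through odd values, $N_n(x)$ increases to the indicator $N^-(x)$ that $x$ is a loss. Through even values it decreases to the indicator $N^+(x)$ that $x$ is not a win. Writing $u^\pm=\E N^\pm(o)$, we have $\delta=u^+-u^-$.

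For $t\in\{0,1/d,\dots,1\}$, let $g_d(t)$ be the probability that $td$ specified children of a site are all unusable. Then
\begin{equation}\label{condmean}
\E\big[N_n(x)\,\big|\,\mc{F}_{h(x)+2}\big]=g_d(F_n(x)).
\end{equation}

We will use Finner's inequality \cite{Finner} in the following form. If $Y_1,\dots,Y_m$ are bounded non-negative functions of finitely many independent variables, and each variable is an argument of at most $r$ of the functions, then
\begin{equation}\label{finner}
\E\prod_iY_i\le\prod_i(\E Y_i^r)^{1/r}.
\end{equation}

\begin{lemma}\label{lem:poisson}
We always have $1-\Lambda t\le g_d(t)\le e^{-\Lambda t/2}$. If $\Lambda\to\lambda\in(0,\infty)$ as $d\to\infty$, then $\max_t|g_d(t)-g(t)|\to0$.
\end{lemma}
\begin{proof}
The lower bound is a union bound. Each underlying variable affects the usability of at most two children of a given site, so \eqref{finner} gives $g_d(t)\le(1-\Lambda/d)^{td/2}\le e^{-\Lambda t/2}$.

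If $\Lambda\to\lambda>0$ then $q\to0$, because $\Lambda\le d(1-q)^{d-1}$. Any $m$ children of a site have $md-\binom m2$ children between them, so they are all usable with probability $(\Lambda/d)^m(1-q)^{-\binom m2}$. Along any sequence with $t\to t'$, the number of usable sites among $td$ given children thus has $m$th factorial moment converging to $(\lambda t')^m$. This number converges in law to a Poisson($\lambda t'$) variable, so $g_d(t)\to g(t')$. Uniform convergence follows.
\end{proof}

For $h(x)\le n-2$, put
\[G_n(x)=\frac1d\sum_{i=1}^dg_d(F_n(x+e_i)).\]
The next lemma says that $F_n$ follows the deterministic recursion $F_n=G_n$ closely, except at sites of exponentially small density. Its tail bound is an instance of the one in \cite{GLSS}.

Let $\mc{V}_x$ be the collection of all the variables $\xi_{x+e_i+e_j}$ and $\tau_{x+e_i+e_j+e_k}$. These are $\mc{F}_{h(x)+2}$-measurable and independent of $\mc{F}_{h(x)+3}$. An event is an \emph{$\epsilon$-fault at $x$} if it is determined by $\mc{V}_x$ and $\mc{F}_{h(x)+3}$, and its conditional probability given $\mc{F}_{h(x)+3}$ is almost surely at most $\epsilon$.

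\begin{lemma}\label{lem:faults}
For $h(x)\le n-2$ and $\eta>0$, the event $\{|F_n(x)-G_n(x)|>\eta\}$ is a $2e^{-2\eta^2d/3}$-fault at $x$. Moreover, given $\epsilon$-faults at $m$ sites with mutual distances greater than $6$, the probability that they all occur is at most $\epsilon^m$.
\end{lemma}
\begin{proof}
Condition on $\mc{F}_{h(x)+3}$. The $d$ indicators $N_n(x+e_i)$ become functions of $\mc{V}_x$, and each variable of $\mc{V}_x$ is an argument of at most three of them. By \eqref{condmean} their average has conditional mean $G_n(x)$. For $\theta\in\R$, \eqref{finner} and Hoeffding's lemma give
\[\E\big[e^{\theta d(F_n(x)-G_n(x))}\,\big|\,\mc{F}_{h(x)+3}\big]\le\big(e^{9\theta^2/8}\big)^{d/3}.\]
Markov's inequality with $\theta=\pm4\eta/3$ proves the first claim.

For the second, let $l$ be the lowest level of the given sites, and condition on $\mc{F}_{l+3}$. This determines the faults on higher levels. Those on level $l$ are conditionally independent, since their collections $\mc{V}_x$ are disjoint. Now use induction on the number of levels.
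\end{proof}

We also need some standard facts about $g$.

\begin{lemma}\label{lem:g}
Let $\lambda\in(0,\infty)$, and let $t_*$ be the fixed point of $g$. Put $t_0=1$ and $t_{k+1}=g(t_k)$. Then $g(t_\pm)=t_\mp$, $t_{2k}\downarrow t_+$ and $t_{2k+1}\uparrow t_-$. If $\lambda\le e$ then $t_-=t_*=t_+$, and if $\lambda<e$ then $\lambda g(t_*)<1$. If $\lambda>e$ then $t_-<t_*<t_+$, and $g(g(t))<t$ for $t\in(t_-,t_*)$.
\end{lemma}
\begin{proof}
The first assertions hold because $g$ is continuous and decreasing. Since $u=\lambda t_*$ solves $ue^u=\lambda$, the sign of $\lambda t_*-1$ is that of $\lambda-e$. On $(0,1)$, the sign of $t-g(g(t))$ is that of
\[Q(t)=\log\lambda-\lambda t-\log\log(1/t).\]
Here $Q(0+)=-\infty$, $Q(1-)=\infty$, and $Q'(t)=-\lambda+1/(t\log(1/t))$. The function $t\log(1/t)$ is unimodal with maximum $1/e$. So for $\lambda\le e$, $Q$ is strictly increasing and has one zero. For $\lambda>e$, $Q$ increases, then decreases, then increases. In that case $Q'(t_*)=-\lambda+1/(\lambda t_*^2)<0$, so $t_*$ is the middle one of exactly three zeros, and $Q>0$ on $(t_-,t_*)$.
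\end{proof}

In the remaining lemmas $d\to\infty$ and $\Lambda\to\lambda$, as in Theorem \ref{thm:sharp}.

\begin{lemma}\label{lem:finite}
Let $\lambda\in(0,\infty)$. For each $k\ge0$ and $\eta>0$ there is a $c>0$ such that
\[\P\big(|F_{k+1}(o)-t_k|>\eta\big)\le e^{-cd}\quad\text{for large }d.\]
Consequently $\limsup\delta\le t_+-t_-$.
\end{lemma}
\begin{proof}
We have $F_1(o)=1=t_0$. Since $g$ is $\lambda$-Lipschitz, $|F_{k+2}(o)-t_{k+1}|$ is at most
\[|F_{k+2}(o)-G_{k+2}(o)|+\max_t|g_d(t)-g(t)|+\lambda\max_i|F_{k+2}(e_i)-t_k|.\]
Each $F_{k+2}(e_i)$ has the law of $F_{k+1}(o)$. The first claim now follows by induction, using Lemmas \ref{lem:poisson} and \ref{lem:faults} and a union bound over $i$. Thus $\E N_k(o)=\E F_{k+1}(o)\to t_k$. As $\delta\le\E N_{2k}(o)-\E N_{2k+1}(o)$ for every $k$, the second claim follows from Lemma \ref{lem:g}.
\end{proof}

\begin{lemma}\label{lem:nodraws}
If $\lambda<e$ then $\delta=0$ for all large $d$.
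\end{lemma}
\begin{proof}
If $o$ is a draw then some usable child is a draw, and every child that is a loss is unusable. The outcomes at the children are $\mc{F}_2$-measurable. The variables $\omega_{e_i}$ are independent of $\mc{F}_2$, and are increasing functions of the $\xi_x$ and $1-\tau_x$. So Harris' inequality, applied conditionally on $\mc{F}_2$, gives
\begin{equation}\label{contract}
\delta\le\frac\Lambda d\sum_{i=1}^d\E\big[\mathbf{1}_{\{e_i\text{ is a draw}\}}\,g_d(F^-)\big],\qquad F^-=\frac1d\sum_{j=1}^dN^-(e_j).
\end{equation}
In particular $\delta\le\Lambda\delta$, which settles the case $\lambda=0$.

Let $\lambda\in(0,e)$. By Lemma \ref{lem:g} we can choose $t\in(0,t_*)$ with $\lambda g(t)<1$, and then an even $n$ with $t_{n-1}>t$. By Lemma \ref{lem:finite}, the event $E=\{F_n(o)<t\}$ has probability at most $e^{-cd}$. Since $F^-\ge F_n(o)$, outside $E$ we have $g_d(F^-)\le g(t)+o(1)$.

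Every draw has a child that is a draw. So if $e_i$ is a draw, then so is one of the at most $d^n$ sites of level $n$ with non-negative coordinates. The outcomes at these sites are independent of $E$, which is determined by $\omega$ on levels up to $n$. Therefore $\P(e_i\text{ is a draw},\,E)\le d^ne^{-cd}\delta$, and \eqref{contract} yields
\[\delta\le\Lambda\big(g(t)+o(1)+d^ne^{-cd}\big)\delta.\]
The coefficient of $\delta$ on the right tends to $\lambda g(t)<1$.
\end{proof}

\begin{lemma}\label{lem:middle}
If $e<\lambda<\infty$ then $\liminf\delta\ge t_+-t_-$.
\end{lemma}
\begin{proof}
Take $a\in(t_-,t_*)$. By Lemma \ref{lem:g}, any $b<g(a)$ close enough to $g(a)$ is positive and has $g(b)<a$. Fix such a $b$, and an $\eta>0$ with
\[g(a)>b+3\eta,\qquad g(b)<a-3\eta.\]
Let $d$ be so large that $\eta d\ge2$ and $|g_d-g|\le\eta$.

Fix $n$. Call a site $x$ with $h(x)<n$ \emph{high} if $n-h(x)$ is odd, and \emph{low} otherwise. Let
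\begin{align*}
W&=\{x\text{ high}:F_n(x)<b\}\cup\{x\text{ low}:F_n(x)>a\},\\
X&=\{x:h(x)\le n-2,\ |F_n(x)-G_n(x)|>\eta\}.
\end{align*}
Since $F_n=1$ on level $n-1$, we have $h\le n-2$ on $W$.

Suppose that $h(x)\le n-2$, that $x\notin X$, and that fewer than $\eta d$ children of $x$ lie in $W$. If $x$ is high then its other children have $F_n\le a$, so $G_n(x)\ge g(a)-2\eta$ and $F_n(x)>b$. If $x$ is low then its other children have $F_n\ge b$, so $G_n(x)\le g(b)+2\eta$ and $F_n(x)<a$. In both cases $x\notin W$.

By Lemma \ref{lem:criteria}(a), $W$ is therefore $s$-supported by $X$, with $s=\lceil4/\eta\rceil\ge6$. By Lemma \ref{lem:faults}, $X$ is $(s,2e^{-2\eta^2d/3})$-sparse. So for every $n\ge1$, Proposition \ref{prop:cages} gives
\[\P(o\in W)\le\epsilon_d:=2K_d(s)e^{-2\eta^2d/3}.\]
Because $\log K_d(s)=o(d)$, we have $\epsilon_d\to0$.

Now $\E N_{n-1}(o)=\E F_n(o)$, which is at least $b-\epsilon_d$ for odd $n$, and at most $a+\epsilon_d$ for even $n$. Letting $n\to\infty$ gives $u^+\ge b-\epsilon_d$ and $u^-\le a+\epsilon_d$. Hence $\liminf\delta\ge b-a$. Finally let $b\uparrow g(a)$ and then $a\downarrow t_-$.
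\end{proof}

When $\Lambda$ is unbounded, the density at low sites must be kept below order $1/\Lambda$, and a vanishing fraction of atypical children can spoil this. We compensate by taking two steps at a time, as in the proof of Theorem \ref{thm:draws}.

\begin{lemma}\label{lem:large}
If $\lambda=\infty$ then $\delta\to1$.
\end{lemma}
\begin{proof}
Fix $n$, define high and low sites as in the last proof, and let
\[W=\{x\text{ high}:F_n(x)<1/16\}.\]
Then $h\le n-3$ on $W$. For high $x$ with $h(x)\le n-3$, and for low $y$, consider the events
\begin{align*}
E_x&=\big\{|F_n(x)-G_n(x)|>1/16\big\},\\
E_y&=\big\{F_n(y)>1/(2\Lambda),\text{ and no child of }y\text{ is in }W\big\}.
\end{align*}
By Lemma \ref{lem:faults}, $E_x$ is an $\epsilon$-fault at $x$, where $\epsilon=2e^{-d/384}$.

We claim that for large $d$, $E_y$ is an $\epsilon$-fault at $y$. Condition on $\mc{F}_{h(y)+3}$, which determines whether $y$ has a child in $W$, and suppose that it has none. By \eqref{condmean} and Lemma \ref{lem:poisson}, each $N_n(y+e_i)$ has conditional mean at most $e^{-\Lambda/32}$. For $E_y$ to occur, at least $m=\lfloor d/(2\Lambda)\rfloor+1$ of them must equal $1$. By \eqref{finner} with $r=3$, this has conditional probability at most
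\[\binom dm e^{-\Lambda m/96}\le\big(2e\Lambda e^{-\Lambda/96}\big)^m\le e^{-\Lambda m/100}\le e^{-d/200},\]
once $\Lambda$ is large. This proves the claim.

Let $X$ be the set of high $x$ with $h(x)\le n-3$ for which at least one of $E_x,E_{x+e_1},\dots,E_{x+e_d}$ occurs. Sites more than $8$ apart remain more than $6$ apart when some are replaced by children. So a union bound and Lemma \ref{lem:faults} show that $X$ is $(8,(d+1)\epsilon)$-sparse.

Let $x\in W\setminus X$, so that $G_n(x)<1/8$. A child $y$ with $F_n(y)\le1/(2\Lambda)$ has $g_d(F_n(y))\ge1/2$, by Lemma \ref{lem:poisson}. There are thus fewer than $d/4$ such children. Every other child $y$ has a child in $W$, since $E_y$ fails. Lemma \ref{lem:criteria}(b) and Proposition \ref{prop:cages} now give
\[\P(o\in W)\le K_d(8)(d+1)\epsilon\le e^{-d/400}\]
for large $d$, uniformly in $n$. By \eqref{condmean} and Lemma \ref{lem:poisson}, letting $n\to\infty$ through odd values, we get $u^-\le e^{-\Lambda/32}+e^{-d/400}$.

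A win has a usable child that is a loss, so $o$ is a win with probability at most $\Lambda u^-$. Since $\Lambda\le d$, we conclude that $1-\delta\le(1+\Lambda)u^-\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sharp}}]
Recall that $\delta=(1-q)^{-d}D(p,q)$. Lemma \ref{lem:nodraws} gives (ii), and also (i) for $\lambda<e$, since then $t_-=t_+$. For $\lambda=e$, (i) follows from Lemmas \ref{lem:g} and \ref{lem:finite}. For $e<\lambda<\infty$ it follows from Lemmas \ref{lem:finite} and \ref{lem:middle}, and for $\lambda=\infty$ it is Lemma \ref{lem:large}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBMS} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith. Subcritical monotone cellular automata. arXiv:2203.01917.

\bibitem{BBPS} P.~Balister, B.~Bollob\'as, M.~Przykucki and P.~Smith. Subcritical $\mathcal{U}$-bootstrap percolation models have non-trivial phase transitions. \emph{Trans. Amer. Math. Soc.} 368, 2016.

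\bibitem{BHMW} R.~Basu, A.~E.~Holroyd, J.~B.~Martin and J.~W\"astlund. Trapping games on random boards. \emph{Ann. Appl. Probab.} 26, 2016.

\bibitem{BKPR} D.~Bhasin, S.~Karmakar, M.~Podder and S.~Roy. On a class of probabilistic cellular automata with size-3 neighbourhood and their applications in percolation games. \emph{Electron. J. Probab.} 28, 2023.

\bibitem{CSS} N.~Cardona-Tob\'on, A.~Sturm and J.~M.~Swart. A min-max random game on a graph that is not a tree. Preprint, 2024.

\bibitem{DDGHS} N.~Dirr, P.~W.~Dondl, G.~R.~Grimmett, A.~E.~Holroyd and M.~Scheutzow. Lipschitz percolation. \emph{Electron. Commun. Probab.} 15:14--21, 2010.

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78, 2012.

\bibitem{Finner} H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20:1893--1901, 1992.

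\bibitem{Gacs} P.~G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103, 2001.

\bibitem{GK} D.~Galvin and J.~Kahn. On phase transition in the hard-core model on $\Z^d$. \emph{Combin. Probab. Comput.} 13, 2004.

\bibitem{GLSS} D.~Gavinsky, S.~Lovett, M.~Saks and S.~Srinivasan. A tail bound for read-$k$ families of functions. \emph{Random Structures Algorithms} 47, 2015.

\bibitem{HSz} I.~Hartarsky and R.~Szab\'o. Subcritical bootstrap percolation via Toom contours. arXiv:2203.16366.

\bibitem{HS} M.~Holmes and T.~S.~Salisbury. Phase transitions for degenerate random environments. arXiv:1911.03037.

\bibitem{HMM} A.~E.~Holroyd, I.~Marcovici and J.~B.~Martin. Percolation games, probabilistic cellular automata, and the hard-core model. \emph{Probab. Theory Related Fields} 174:1187--1217, 2019.

\bibitem{HM} A.~E.~Holroyd and J.~B.~Martin. Galton--Watson games. \emph{Random Structures Algorithms} 59, 2021.

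\bibitem{KS} R.~M.~Karp and M.~Sipser. Maximum matchings in sparse random graphs. In \emph{22nd Annual Symposium on Foundations of Computer Science}, 364--375, 1981.

\bibitem{Toom} A.~L.~Toom. Stable and attractive trajectories in multicomponent systems. In \emph{Multicomponent Random Systems}, 549--575. Dekker, 1980.
\end{thebibliography}

\end{document}
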